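\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title{On the truncation problem for long-range percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider percolation on $\Z^d$, $d\ge2$, in which the edge $\{x,y\}$ is open with probability $1-e^{-\beta J(x-y)}$. Assuming only that the even kernel $J$ is not supported on a line, we show that for every supercritical $\beta$ an infinite cluster survives the removal of all sufficiently long edges. No decay, regularity or further symmetry is required. For nonsummable kernels this answers the truncation question, including the planar case. The method also gives a universal bound $p_c\le C/\deg$ for Cayley graphs of abelian groups of rank at least two. The proofs propagate connectivity along the paths of a lattice adapted to the kernel.
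\end{abstract}

{\footnotesize
\begin{center}
\textit{Keywords.} Long-Range Percolation $\cdot$ Truncation $\cdot$ Critical Value $\cdot$ Lattice Paths
\end{center}}

\section{Introduction}\label{sec:intro}

Much of the theory of supercritical percolation rests on the fact that an infinite cluster can be built from connections of bounded size. For the nearest neighbor model on $\Z^d$, this goes back to Grimmett and Marstrand \cite{GM}. Here we study the corresponding question for long-range models. Given a kernel $J:\Z^d\to[0,\infty)$ and $\beta>0$, the edges $\{x,y\}\subset\Z^d$ are open independently with probabilities
\[
1-e^{-\beta J(x-y)}.
\]
We say that $\beta J$ \emph{percolates} if the open cluster of the origin is infinite with positive probability, and we put
\[
\beta_c(J):=\inf\{\beta>0:\beta J\text{ percolates}\},\qquad J_n:=J\,1_{\{|x|\le n\}}.
\]
The truncation problem asks whether $\beta_c(J_n)\to\beta_c(J)$ as $n\to\infty$. We solve it under the following two hypotheses.
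\begin{itemize}
\item[(J1)] \emph{(Evenness)} $J(0)=0$, and $J(-x)=J(x)$ for all $x$.
\item[(J2)] \emph{(Nontriviality)} The support of $J$ contains two linearly independent vectors.
\end{itemize}
Condition (J1) only says that edges are unoriented. Condition (J2) cannot be dropped: if $J$ is supported on a line, then $\beta_c(J_n)=\infty$ for all $n$, while $\beta_c(J)$ may be finite \cite{NS}. On the other hand, two independent vectors $v_1,v_2$ in the support generate a square grid $\Z v_1+\Z v_2$, so (J2) gives $\beta_c(J_n)<\infty$ for large $n$. The resulting bound depends only on $J(v_1)$ and $J(v_2)$. The difficulty is to exploit the whole kernel, whose mass may be spread over arbitrary directions and scales.

\begin{thm}[Truncation theorem]\label{thm:main}
If $J$ satisfies (J1) and (J2), then
\[
\lim_{n\to\infty}\beta_c(J_n)=\beta_c(J).
\]
\end{thm}

This convergence was proved by Meester and Steif \cite{MS} for exponentially decaying kernels, by Berger \cite{Be} for kernels behaving like $|x|^{-s}$ with $d<s<2d$, and by B\"aumler \cite{Ba1} for irreducible kernels which have the symmetries of the lattice and satisfy $J(x)=O(|x|^{-2d})$. Theorem~\ref{thm:main} needs no relation between the length of an edge and its weight. For example, it applies to $J=\sum_k k^{-2}1_{\{\pm x_k\}}$ for every sequence of nonzero vectors $x_k$ which do not all lie on one line through the origin.

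The nonsummable case has its own history. There the untruncated graph is almost surely connected if the support generates $\Z^d$, see \cite{GKM}. Whether some finite truncation percolates is known as the \emph{truncation question}.

\begin{thm}\label{thm:nonsum}
Let $p:\Z^d\to[0,1]$ satisfy (J1), (J2) and $\sum_xp(x)=\infty$. Open the edges $\{x,y\}$ independently with probabilities $p(x-y)$. Then there is $n\in\N$ such that the open edges of length at most $n$ almost surely form an infinite cluster.
\end{thm}

The question has been studied since the work of Sidoravicius, Surgailis and Vares \cite{SSV}. In dimensions $d\ge3$, positive answers are due to Friedli and de Lima \cite{FL} for edges parallel to the axes and to B\"aumler \cite{Ba2} for general edge directions. In the plane, the results of \cite{SSV,MSV,Be,FLS,LS,CL} impose additional regularity or divergence conditions. To our knowledge, the case $d=2$ was open even for edges parallel to the axes. By the comparison inequalities of \cite{ACCN}, used as in \cite{FL}, Theorem~\ref{thm:nonsum} also shows that a ferromagnetic Potts model with nonsummable couplings satisfying (J1) and (J2) has, at each temperature, a finite truncation with long-range order.

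Theorem~\ref{thm:main} removes the decay assumption from the continuity result of \cite{Ba1}.

\begin{cor}\label{cor:cont}
Let $J$ be summable and satisfy (J1) and (J2). If kernels $J^k$ satisfying (J1) converge to $J$ in $\ell^1(\Z^d)$, then $\beta_c(J^k)\to\beta_c(J)$.
\end{cor}

Indeed, if $\beta>\beta'>\beta_c(J)$, then $\beta'J_n$ percolates for some $n$, and $\beta J^k\ge\beta'J_n$ for large $k$. For the other inequality we use \cite[Theorem 1.1]{DT}: the critical value of a summable kernel is the supremum of all $\beta$ for which some finite set $S\ni0$ satisfies
\[
\sum_{x\in S,\;y\notin S}\bigl(1-e^{-\beta J(x-y)}\bigr)\,\PP(0\text{ is joined to $x$ within }S)<1 .
\]
For fixed $\beta$ and $S$, this condition is open in $\ell^1(\Z^d)$, and the corollary follows.

Our estimates are uniform in the kernel, and this has a further consequence. Easo and Hutchcroft \cite[Section 7]{EH} conjectured that the critical probability $p_c$ of bond percolation is at most a universal constant over the degree, for every infinite transitive simple graph which is not one-dimensional. A bound of this type for isotropic kernels in dimensions $d\ge3$ is given in \cite{Ba2}. We prove the conjecture for abelian Cayley graphs. The nonabelian case is not addressed here.

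\begin{thm}\label{thm:degree}
There is a universal constant $C_0$ with the following property. If $\Gamma$ is an abelian group of rank at least two and $S=-S\subset\Gamma\setminus\{0\}$ is a finite generating set, then the associated Cayley graph satisfies $p_c\le C_0/|S|$.
\end{thm}

One step of our argument resembles the proof by Jarohs and Weth \cite{JW} of the strong maximum principle for nonlocal operators, where the kernel also satisfies only a nontriviality condition. They isolate a property of pairs of sets which transfers positivity from one set to the other. They then choose a lattice adapted to the kernel and apply the property along lattice paths which stay in a prescribed region. We phrase our propagation property after theirs, with positivity on a set replaced by the presence of $m$ cluster vertices in it. Our lattice is adapted to an ellipse, and a one-step steering estimate plays a role similar to their lemma on localized paths. The outcome is that a slightly larger kernel percolates whenever, in some ellipse, the cluster is very likely to advance in every direction.

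If percolation fails, every ellipse therefore has a blocked direction. Cutting successively in blocked directions produces a decreasing sequence of polygons. The main step is a bound for the mass of the kernel outside the last polygon which does not depend on the number of cuts. It implies that clusters stay in a strip with probability bounded from below, and this contradicts our hypotheses.

Several tools come from elsewhere. Sprinkling and dynamic renormalization are taken from \cite{GM}. Martineau and Tassion \cite{MT} adapted them to finite range models on abelian groups, using uniqueness of the infinite cluster and only the symmetry $x\mapsto-x$, and we use these two ingredients in a similar way. The cutting procedure resembles the outlier removal of \cite{DV}. Growing clusters by adding longer and longer edges is a classical device, see \cite{NS,Be}.

Section~\ref{sec:general} states the results in the form in which we prove them, and Section~\ref{sec:prelim} contains preliminary estimates. The propagation argument is carried out in Section~\ref{sec:lattice} and the mass bound is proved in Section~\ref{sec:mass}. Section~\ref{sec:proofs} concludes the proofs. Three facts from plane geometry are proved in the Appendix.

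Throughout, $|S|$ is the cardinality of a set of vertices, and $J(S):=\sum_{x\in S}J(x)$. The closed disc of radius $r$ about $0\in\R^2$ is denoted by $B_r$. Ellipses and strips in $\R^2$ are closed, have nonempty interior and are symmetric about $0$.

\section{Main results in a general setting}\label{sec:general}

Let $\Gamma$ be a finitely generated abelian group. A \emph{kernel} is a function $K:\Gamma\to[0,\infty)$ satisfying (J1). We realize all kernels on one probability space. Let $\tau_{\{x,y\}}$ be independent exponential variables of mean one, and call $\{x,y\}$ \emph{$K$-open} if $\tau_{\{x,y\}}\le K(x-y)$. For $S,R\subset\Gamma$ we put
\[
\cC_R(S;K):=S\cup\{y:\ y\text{ is joined to $S\cap R$ by a $K$-open path in }R\},
\]
and we omit $R$ if $R=\Gamma$. By Harris' inequality, events which are all increasing, or all decreasing, in the variables $\tau$ are positively correlated.

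The following quantity measures how far a kernel is from being one-dimensional:
\[
J_\perp:=\inf\{J(\Gamma\setminus H):\ H\subset\Gamma\text{ is a subgroup of rank at most one}\}.
\]

\begin{thm}\label{thm:uniform}
There is a universal constant $C_0$ such that every finitely supported kernel $J:\Gamma\to[0,1]$ with
\[
\|J\|_1\ge C_0\qquad\text{and}\qquad\|J\|_1\,J_\perp\ge C_0\|J\|_\infty
\]
percolates.
\end{thm}

Theorem~\ref{thm:nonsum} follows by taking $J=p\,1_{\{|x|\le n\}}$ with $n$ large. Indeed, $\|J\|_1\to\infty$, while $J_\perp$ stays bounded away from zero by (J2). Moreover, $1-e^{-p}\le p$, and the existence of an infinite cluster has probability zero or one by ergodicity. Theorem~\ref{thm:degree} is trivial if $|S|<C_0$. Otherwise it follows by taking $J=\frac{C_0}{|S|}1_S$, since then $\|J\|_1=C_0$ and $J_\perp\ge\|J\|_\infty$.

For summable kernels we use the following hypothesis.
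\begin{itemize}
\item[(S)] $J$ is a summable kernel on $\Z^d$, $d\ge2$, its support generates $\Z^d$, and $\theta:=\PP(|\cC(0;J)|=\infty)>0$.
\end{itemize}

\begin{thm}\label{thm:summable}
Assume (S), and let $\eps\in(0,1]$. Then $(1+\eps)^2J_n$ percolates for some $n\in\N$.
\end{thm}

Both theorems rest on one estimate. To state it, we fix a homomorphism $\pi:\Gamma\to\R^2$. Under (S), it will always be the projection onto the first two coordinates. A planar set which is used as a set of vertices stands for its preimage under $\pi$, and for a linear form $\phi$ on $\R^2$ we write $\phi(x)$ for $\phi(\pi x)$. Inclusions between two planar sets are meant in $\R^2$.

\begin{defi}\label{def:barrier}
Let $K$ be a finitely supported kernel, $A\subset\Gamma$ a finite set, $\delta\in(0,1)$ and $N\ge2$. Given linear forms $\phi_1,\dots,\phi_N$ on $\R^2$, put
\[
Q_0:=\R^2,\qquad Q_k:=\{v\in\R^2:\ |\phi_j(v)|\le1\text{ for }j=1,\dots,k\}.
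\]
We call $\phi_1,\dots,\phi_N$ a \emph{$\delta$-barrier sequence for $(K,A)$} if $Q_2$ is bounded, $\supp K\subset Q_2$, and
\begin{equation}\label{eq:barrier}
\PP\Bigl(\cC_{3Q_{j-1}}(A;K)\subset\{|\phi_j|\le\tfrac1{20}\}\Bigr)\ge\delta\qquad\text{for }j=1,\dots,N.
\end{equation}
\end{defi}

Note that \eqref{eq:barrier} forces $A\subset\frac1{20}Q_N$, and that it remains true for every smaller kernel.

\begin{thm}[Mass bound]\label{thm:mass}
For $\eps\in(0,1]$ and $\delta,\eta\in(0,1)$ there is $C_*=C_*(\eps,\delta,\eta)>0$ with the following property. Let $\phi_1,\dots,\phi_N$ be a $\delta$-barrier sequence for $((1+\eps)K,A)$, and put $K^{(k)}:=K1_{Q_k}$. Suppose that $s_0\in\N$ satisfies:
\begin{itemize}
\item[(a)] $\PP\bigl(|\cC(A;K^{(N)})|<s_0\bigr)\le\delta^3/4$.
\item[(b)] For $2\le k\le N$, $t\in[1,1+\eps]$, $s\ge s_0$ and $R=\frac1{10}Q_k$,
\[
\PP\bigl(|\cC_R(A;tK^{(k)})|\ge s\bigr)\ge\delta^2/2\quad\Longrightarrow\quad\PP\bigl(|\cC_R(0;tK^{(k)})|\ge s/2\bigr)\ge\eta .
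\]
\end{itemize}
Then $K(\Gamma\setminus Q_N)\le C_*/s_0$.
\end{thm}

It is essential that $C_*$ does not depend on $N$ or $A$. If $A=\{0\}$, then (b) always holds with $\eta=\delta^2/2$.

\section{Preliminaries on the probabilistic setting}\label{sec:prelim}

We repeatedly use the inequality $1-e^{-x}\ge x/(1+x)$ for $x\ge0$. It shows that a sum $Y$ of independent Bernoulli variables satisfies
\begin{equation}\label{eq:bern}
\EE e^{-hY}\le e^{-h\EE Y/2}\qquad\text{for }0<h\le1.
\end{equation}

Once a cluster has been explored, the edges leaving it are no longer fresh. We replace them by new edges of small intensity.

\begin{defi}
Let $K$ be a finitely supported kernel, let $S,R\subset\Gamma$ with $S$ finite, and let $\kappa\in(0,1]$. Independently, open each edge $\{x,y\}\subset R\setminus S$ with probability $1-e^{-K(x-y)}$, and each edge between $S\cap R$ and $R\setminus S$ with probability $1-e^{-\kappa K(x-y)}$. The set $S'$ consisting of $S$ and all vertices joined to it is called the \emph{$\kappa$-extension of $S$ in $R$}.
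\end{defi}

The next lemma is a form of the sprinkling argument of \cite{GM}.

\begin{lemma}\label{lem:sprinkle}
For $T\subset\Gamma$ and $m\in\N$, the $\kappa$-extension satisfies
\begin{align}
\PP(S'\cap T=\varnothing)&\le\PP\bigl(\cC_R(S;K)\cap T=\varnothing\bigr)^\kappa,\label{eq:spr1}\\
\PP(|S'\cap T|<m)&\le e\,\Bigl(\EE e^{-|\cC_R(S;K)\cap T|/m}\Bigr)^\kappa.\label{eq:spr2}
\end{align}
\end{lemma}

\begin{proof}
Let $h>0$, and mark the vertices of $T\setminus S$ independently with probability $1-e^{-h}$. Let $V$ be the set of vertices of $R\setminus S$ which are marked or are joined to a marked vertex within $R\setminus S$. Put $Z:=\sum_{x\in S\cap R,\,y\in V}K(x-y)$. The law of $Z$ does not depend on $\kappa$. The set $S'$ contains no marked vertex if and only if all edges from $S\cap R$ to $V$ are closed. Hence, by Jensen's inequality,
\[
\EE e^{-h|S'\cap T|}=e^{-h|S\cap T|}\,\EE e^{-\kappa Z}\le\bigl(e^{-h|S\cap T|}\,\EE e^{-Z}\bigr)^\kappa=\bigl(\EE e^{-h|\cC_R(S;K)\cap T|}\bigr)^\kappa .
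\]
The last equality is the first one with $\kappa=1$. Letting $h\to\infty$ gives \eqref{eq:spr1}, and Markov's inequality with $h=1/m$ gives \eqref{eq:spr2}.
\end{proof}

A set which is hit with very high probability is hit many times.

\begin{lemma}\label{lem:many}
Let $K$ be a finitely supported kernel, let $T\subset R\subset\Gamma$, and let $A\subset R\setminus T$ be finite. Then, for $\ell\in\N$ and $b:=(2+2\|K\|_1)^{-1}$,
\[
\PP\bigl(|\cC_R(A;K)\cap T|<\ell\bigr)\le e\,\PP\bigl(\cC_R(A;K)\cap T=\varnothing\bigr)^{b/\ell}.
\]
\end{lemma}

\begin{proof}
Let $V:=\cC_{R\setminus T}(A;K)$, and let $Y$ count the vertices of $T$ with a $K$-open edge to $V$. Then $Y\le|\cC_R(A;K)\cap T|$, and the two numbers vanish simultaneously. Given $V$, the variable $Y$ is a sum of independent Bernoulli variables with means $1-e^{-w_y}$, where $w_y:=K(V-y)\le\|K\|_1$ for $y\in T$. With $Z:=\sum_{y\in T}w_y$, we have $\PP(Y=0\mid V)=e^{-Z}$ and $\EE[Y\mid V]\ge2bZ$. By \eqref{eq:bern} and Jensen's inequality,
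\[
\PP(Y<\ell)\le e\,\EE e^{-Y/\ell}\le e\,\EE e^{-bZ/\ell}\le e\,\PP(Y=0)^{b/\ell}.\qedhere
\]
\end{proof}

A summable kernel whose support generates $\Z^d$ has almost surely at most one infinite cluster \cite{AKN,GKN}. Under (S), there is thus almost surely exactly one infinite $J$-open cluster, which we denote by $\cC_\infty$.

\begin{lemma}\label{lem:unique}
Assume (S), and let $\alpha>0$.
\begin{itemize}
\item[(i)] There is $m\in\N$ such that $\PP(|W\cap\cC_\infty|<\theta m/2)\le\alpha$ for every $W\subset\Z^d$ with $|W|=m$.
\item[(ii)] For every finite set $A\ni0$ there are a finite set $\Lambda\supset A$ and $r_0>0$ such that
\[
\PP\bigl(0\in\cC_\infty\ \text{ and }\ \cC_R(A;K)\not\subset\cC_R(0;K)\cup\Lambda\bigr)\le\alpha
\]
whenever $R\supset\Lambda$ and $K$ is a kernel with $tJ_{r_0}\le K\le tJ$ for some $t\in[1,2]$.
\item[(iii)] For every finite set $A$ and every $r>0$,
\[
\lim_{n\to\infty}\PP\bigl(\cC(A;J_n)\text{ lies in some strip of half-width }r\bigr)\le\PP(A\cap\cC_\infty=\varnothing).
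\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Product measures are mixing, so the covariance of the events $\{0\in\cC_\infty\}$ and $\{x\in\cC_\infty\}$ tends to zero as $|x|\to\infty$. Thus $|W\cap\cC_\infty|$ has mean $\theta m$ and variance $o(m^2)$, uniformly in $W$. Chebyshev's inequality gives the claim.

(ii) For $\Lambda_L:=[-L,L]^d\cap\Z^d\supset A$, let $U_L(t)$ be the event that two vertices of $A$ are both joined to $\Z^d\setminus\Lambda_L$ by $tJ$-open paths, but are not joined to each other by such a path within $\Lambda_L$. These events decrease in $L$, and their intersection is null by uniqueness of the infinite $tJ$-open cluster. The event $U_L(t)$ depends only on the edges meeting $\Lambda_L$. These have finite total weight, so $\PP(U_L(t))$ is continuous in $t$. By Dini's theorem, there is $L$ with $\PP(U_L(t))\le\alpha/2$ for all $t\in[1,2]$. Put $\Lambda:=\Lambda_L$, and choose $r_0\ge\operatorname{diam}\Lambda$ such that the event
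\[
U':=\{0\in\cC_\infty,\ \cC(0;J_{r_0})\subset\Lambda\}
\]
has probability at most $\alpha/2$.

Suppose that $0\in\cC_\infty$ and that neither $U_L(t)$ nor $U'$ occurs. Then every $x\in A$ with $\cC(x;K)\not\subset\Lambda$ is joined to $0$ by a $tJ$-open path in $\Lambda$. This path is $K$-open since $r_0\ge\operatorname{diam}\Lambda$. Hence $\cC_R(A;K)\subset\cC_R(0;K)\cup\Lambda$.

(iii) The events decrease in $n$. On their intersection, $\cC(A;J)$ lies in a strip of half-width $r$, by compactness of the set of directions. The preimage of a strip has density zero in $\Z^d$, whereas $\cC_\infty$ has density $\theta$ almost surely by the ergodic theorem. So $A\cap\cC_\infty=\varnothing$ almost surely on this intersection.
\end{proof}

\section{Propagation along lattice paths}\label{sec:lattice}

We fix $a:=10^{-3}$. An ellipse $D\subset\R^2$ is the unit ball of a scalar product $\langle\cdot,\cdot\rangle$ with norm $\|\cdot\|$. Unit vectors always refer to this norm. For a unit vector $u$, we consider the cap
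\[
H_u:=\{v\in D:\ \langle u,v\rangle\ge a\}.
\]
We choose orthogonal vectors $v_1,v_2$ of norm $a/2$ and let
\[
G:=\Z v_1+\Z v_2 .
\]
Two sites $z,z'\in G$ are \emph{neighbors} if $z-z'\in\{\pm v_1,\pm v_2\}$. To each site we attach the sets
\[
M_z:=z+a^{-1}D\qquad\text{and}\qquad R_z:=z+(a^{-1}+2)D.
\]
Each point of $\R^2$ lies in at most $N_0$ of the sets $R_z$, where $N_0$ is a universal constant. The following observation, proved in the Appendix, lets us follow a path in $G$ without drifting away from it.

\begin{lemma}\label{lem:step}
If $z,z'\in G$ are neighbors and $w\in M_z$, then $w+D\subset R_{z'}$, and $w+H_u\subset M_{z'}$ for some unit vector $u$.
\end{lemma}

In the rest of this section, $\eps\in(0,1]$ is given, $\kappa:=\eps/N_0$, and $K$ is a finitely supported kernel. The next notion plays the role of the subsolution property in \cite{JW}.

\begin{defi}
Let $m\in\N$. A pair $(z,z')$ of neighbors has the \emph{propagation property} $(P_m)$ if, for every finite $S\subset\Gamma$ with $|S\cap M_z|\ge m$, the $\kappa$-extension $S'$ of $S$ in $R_{z'}$ satisfies
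\[
\PP(|S'\cap M_{z'}|\ge m)\ge\tfrac9{10}.
\]
\end{defi}

\begin{prop}\label{prop:prop}
Suppose that $M_0$ contains at least $m$ vertices and that all pairs of neighbors have property $(P_m)$. Then $(1+\eps)K$ percolates.
\end{prop}

\begin{proof}
Take independent configurations $\omega$ and $\omega_z$, $z\in G$. Here $\omega$ has kernel $K$, while $\omega_z$ has kernel $\kappa K$ and is restricted to the edges within $R_z$. Their union $\bar\omega$ is dominated by percolation with kernel $(1+N_0\kappa)K=(1+\eps)K$. Suppose that this kernel does not percolate. Then all clusters of $\bar\omega$ are finite almost surely.

We start with a set $S=S_0$ of $m$ vertices in $M_0$, and we declare the site $0$ examined and accepted. At each step we take the first unexamined site $z'$, in a fixed enumeration of $G$, which has an accepted neighbor. We enlarge $S$ to the set $S'$ of vertices reached from $S$ by using $\omega_{z'}$ on the edges between $S\cap R_{z'}$ and $R_{z'}\setminus S$, and $\omega$ on the edges within $R_{z'}\setminus S$. We accept $z'$ if $|S'\cap M_{z'}|\ge m$, and we continue with $S'$ in either case. The current set always lies in the $\bar\omega$-cluster of $S_0$, so it is finite.

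To determine $S'$, we only reveal edges with an endpoint in $S'$. Given the past, the $\omega$-edges with no endpoint in the current set, and the configurations $\omega_z$ of unexamined sites, therefore have their original law. Thus $S'$ is conditionally distributed as the $\kappa$-extension of $S$ in $R_{z'}$. By $(P_m)$, each site is accepted with conditional probability at least $9/10$.

It follows that the accepted set dominates the cluster of an open origin in independent site percolation on $G\cong\Z^2$ with parameter $9/10$, see \cite[Lemma 1]{GM}. This parameter is supercritical, since the critical one is at most $7/8$, see \cite[Section 1.6]{Gr}. So infinitely many sites are accepted with positive probability. As each vertex lies in finitely many sets $M_z$, the $\bar\omega$-cluster of $S_0$ is then infinite, a contradiction.
\end{proof}

We verify the propagation property in two situations.

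\begin{lemma}\label{lem:point}
Suppose that there is an ellipse $D$ with $\PP(\cC_D(0;K)\cap H_u=\varnothing)\le10^{-1/\kappa}$ for all unit vectors $u$. Then $(1+\eps)K$ percolates.
\end{lemma}

\begin{proof}
Let $z,z'$ be neighbors, and let $S$ meet $M_z$. By Lemma~\ref{lem:step} and translation invariance, $\cC_{R_{z'}}(S;K)$ misses $M_{z'}$ with probability at most $10^{-1/\kappa}$. So \eqref{eq:spr1} gives $(P_1)$, and Proposition~\ref{prop:prop} applies.
\end{proof}

In the second situation we start from a large set $A$. The threshold must not depend on this set.

\begin{lemma}\label{lem:seed}
Assume (S). There is $\delta_0=\delta_0(J,\eps)\in(0,1)$ such that for every finite set $A\ni0$ there is $r_1>0$ with the following property. Let $n\ge r_1$ and $K:=(1+\eps)J_n$, and suppose that an ellipse $D\supset B_{r_1}$ satisfies
\[
\PP\bigl(\cC_D(A;K)\cap H_u=\varnothing\bigr)\le\delta_0\qquad\text{for all unit vectors }u.
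\]
Then $(1+\eps)K$ percolates.
\end{lemma}

\begin{proof}
Choose $\gamma\in(0,1)$ with $e(3\gamma)^\kappa\le1/10$. Let $m$ be given by Lemma~\ref{lem:unique}(i) with $\alpha=\gamma$, and fix $\ell\in\N$ with $e^{-\ell/m}\le\gamma$. Then choose $\delta_0\in(0,1)$ such that
\[
e\,\delta_0^{1/(\ell(2+4\|J\|_1))}\le\gamma\theta/4 .
\]
Given $A$, let $\Lambda$ and $r_0$ be as in Lemma~\ref{lem:unique}(ii) with $\alpha=\gamma\theta/4$. Take $r_1\ge r_0$ so large that $\Lambda\subset\frac a2B_{r_1}$ and that $B_{r_1}$ contains $m$ vertices.

For $D$ as in the statement, we have $\Lambda\subset D\setminus H_u$ for all unit vectors $u$. Lemmas~\ref{lem:many} and \ref{lem:unique}(ii) then give
\begin{equation}\label{eq:defect}
\PP\bigl(0\in\cC_\infty,\ |\cC_D(0;K)\cap H_u|<\ell\bigr)\le\gamma\theta/2 .
\end{equation}
Let $z,z'$ be neighbors, let $S$ be finite, and let $W\subset S\cap M_z$ have $m$ elements. Call $w\in W$ defective if $w\in\cC_\infty$ and $|\cC_{R_{z'}}(w;K)\cap M_{z'}|<\ell$. By Lemma~\ref{lem:step} and \eqref{eq:defect}, each $w$ is defective with probability at most $\gamma\theta/2$. By Markov's inequality and the choice of $m$, the following holds with probability at least $1-2\gamma$: fewer than $\theta m/2$ vertices of $W$ are defective, and at least $\theta m/2$ belong to $\cC_\infty$. In this case $|\cC_{R_{z'}}(S;K)\cap M_{z'}|\ge\ell$. Hence \eqref{eq:spr2} yields
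\[
\PP(|S'\cap M_{z'}|<m)\le e\,(2\gamma+e^{-\ell/m})^\kappa\le\tfrac1{10}.
\]
This is $(P_m)$, and Proposition~\ref{prop:prop} applies.
\end{proof}

When these criteria fail, they supply barriers. The construction uses a second geometric fact from the Appendix.

\begin{lemma}\label{lem:cut}
Let $Q=-Q\subset\R^2$ be compact and convex with nonempty interior. There is an ellipse $D\supset3Q$ such that, for every unit vector $u$, the set $\{v\in Q:|\langle u,v\rangle|\le20a\}$ has at most half the area of $Q$.
\end{lemma}

\begin{lemma}\label{lem:barriers}
Suppose that $K$ does not percolate. Let $A=-A$ be finite, $\delta_0\in(0,1)$ and $r>0$. Assume that every ellipse $D\supset B_r$ has a unit vector $u$ with
\[
\PP\bigl(\cC_D(A;K)\cap H_u=\varnothing\bigr)\ge\delta_0 .
\]
Then there is a $\delta_0^2$-barrier sequence $\phi_1,\dots,\phi_{N+1}$ for $(K,A)$, with $N\ge2$, such that $B_r\subset Q_N$ and the strip $\{|\phi_{N+1}|\le1\}$ has half-width less than $r$.
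\end{lemma}

\begin{proof}
Let $\phi_1,\phi_2$ be the two coordinate functions divided by a number $L$. For large $L$, the square $Q_2$ contains $B_r$ and $\supp K$. Moreover, \eqref{eq:barrier} holds for $j=1,2$ with $\delta=\delta_0^2$, because $\cC(A;K)$ is almost surely finite.

Suppose that $\phi_1,\dots,\phi_k$ have been constructed and that $B_r\subset Q_k$. Let $D\supset3Q_k$ be given by Lemma~\ref{lem:cut}, let $u$ be given by the assumption, and put
\[
\phi_{k+1}:=\frac{\langle u,\cdot\rangle}{20a}.
\]
The map $x\mapsto-x$ preserves $K$, $A$ and $D$, and it exchanges $H_u$ and $H_{-u}$. By Harris' inequality, $\cC_D(A;K)$ misses both caps with probability at least $\delta_0^2$. Since $A\subset3Q_k\subset D$, this gives \eqref{eq:barrier} for $j=k+1$.

The area of $Q_{k+1}$ is at most half that of $Q_k$. So we eventually reach an index $N$ with $B_r\subset Q_N$ and $B_r\not\subset Q_{N+1}$. The strip $\{|\phi_{N+1}|\le1\}$ then does not contain $B_r$.
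\end{proof}

\section{Proof of the mass bound}\label{sec:mass}

In this section we work under the hypotheses of Theorem~\ref{thm:mass}. The idea is as follows. If clusters of size $s$ are available, a single cut can remove only mass of order $1/s$. A much larger amount of removed mass must then be spread out, so its edges lead to many disjoint regions. This doubles the cluster size, and repeating the argument bounds the total mass by a convergent series.

We need one more fact from the Appendix.

\begin{lemma}\label{lem:two}
For $2\le k\le N$ there are $i,j\le k$ such that the parallelogram $P_k:=\{|\phi_i|\le1,\ |\phi_j|\le1\}$ satisfies $Q_k\subset P_k\subset2Q_k$.
\end{lemma}

Thus two barriers suffice to confine the cluster, whatever the value of $k$.

\begin{lemma}\label{lem:narrow}
For $2\le k\le N$ and $t\in[1,1+\eps]$ we have $\PP\bigl(\cC(A;tK^{(k)})\subset\frac1{10}Q_k\bigr)\ge\delta^2$.
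\end{lemma}

\begin{proof}
Apply \eqref{eq:barrier} to the two indices from Lemma~\ref{lem:two}. By Harris' inequality, with probability at least $\delta^2$ we have
\[
\cC_{3Q_k}(A;tK^{(k)})\subset\tfrac1{20}P_k\subset\tfrac1{10}Q_k .
\]
A $tK^{(k)}$-open edge starting in $\frac1{10}Q_k$ ends in $3Q_k$. So on this event the restricted cluster is the whole cluster.
\end{proof}

We put
\[
f(k,t,s):=\PP\bigl(|\cC(A;tK^{(k)})|<s\bigr)\qquad\text{and}\qquad C_1:=\log(2/\delta^3).
\]
A triple $(k,t,s)$ is called \emph{admissible} if $2\le k\le N$, $t\in[1,1+\eps]$, $s\ge s_0$ is an integer, and $f(k,t,s)\le\delta^3/2$.

\begin{lemma}\label{lem:single}
If $(k,t,s)$ is admissible, then
\begin{align}
K(Q_{j-1}\setminus Q_j)&\le C_1/s\qquad\text{for }j=1,\dots,k,\label{eq:single1}\\
K\bigl((v+\tfrac14Q_k)\setminus Q_k\bigr)&\le C_1/s\qquad\text{for }v\in\R^2.\label{eq:single2}
\end{align}
\end{lemma}

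\begin{proof}
For $j\le k$, let
\[
F_j:=\{x\in2Q_{j-1}\setminus Q_k:\ |\phi_j(x)|>\tfrac12\}.
\]
We claim that $K(F_j)\le C_1/s$. Put $S:=\cC(A;tK^{(k)})$. By Lemma~\ref{lem:narrow}, \eqref{eq:barrier} and Harris' inequality, the event
\[
E:=\bigl\{S\subset\tfrac1{10}Q_k\bigr\}\cap\bigl\{\cC_{3Q_{j-1}}(A;tK)\subset\{|\phi_j|\le\tfrac1{20}\}\bigr\}
\]
has probability at least $\delta^3$. For $y\in\frac1{10}Q_k$ and $x\in F_j$, we have $y+x\in3Q_{j-1}$ and $|\phi_j(y+x)|>\frac25$. On $E$, therefore, none of the edges $\{y,y+x\}$ with $y\in S$ and $x\in F_j$ is $tK$-open. If $S\subset\frac1{10}Q_k$, different pairs $(y,x)$ give different edges. Moreover, edges with displacement outside $Q_k$ are independent of $S$. Hence
\[
\delta^3\le\PP(E)\le f(k,t,s)+e^{-sK(F_j)}\le\delta^3/2+e^{-sK(F_j)},
\]
and the claim follows.

Since $Q_{j-1}\setminus Q_j\subset F_j$, we obtain \eqref{eq:single1}. For \eqref{eq:single2}, suppose that the set in question contains a point $x_0$, and take $j\le k$ with $x_0\in Q_{j-1}\setminus Q_j$. Then the set is contained in $(x_0+\frac12Q_k)\setminus Q_k\subset F_j$.
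\end{proof}

\begin{lemma}\label{lem:double}
Let $(k,t,s)$ be admissible, let $2\le l<k$, and suppose that $sK(Q_l\setminus Q_k)\ge\lambda$. Then, for every $\kappa\in(0,1]$,
\[
f\bigl(l,(1+\kappa)t,2s\bigr)\le f(k,t,s)+e^{1-c_1\kappa\lambda},\qquad\text{where }c_1:=\frac{\eta}{32(2+C_1)}.
\]
\end{lemma}

\begin{proof}
Put $R:=\frac1{10}Q_k$. By Lemma~\ref{lem:narrow}, we have $|\cC_R(A;tK^{(k)})|\ge s$ with probability at least $\delta^2-\delta^3/2\ge\delta^2/2$. So hypothesis (b) gives
\begin{equation}\label{eq:eta}
\PP\bigl(|\cC_{z+R}(z;tK^{(k)})|\ge s/2\bigr)\ge\eta\qquad\text{for every }z\in\Gamma.
\end{equation}

\noindent\emph{Claim:} Every deterministic set $W$ of $s$ vertices satisfies
\begin{equation}\label{eq:laplace}
\EE e^{-|\cC(W;tK^{(l)})|/(2s)}\le e^{-c_1\lambda}.
\end{equation}
To prove this, we sample the edges with displacement in $X:=Q_l\setminus Q_k$ as follows. Each ordered pair $(y,z)$ with $z-y\in X$ independently carries an arrow with probability $1-e^{-tK(z-y)/2}$, and an edge is open if it carries an arrow in either direction. The arrows are independent of the $tK^{(k)}$-open edges.

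Tile $\R^2$ by half-open translates of $\frac18P_k$. In the coordinates $(\phi_i,\phi_j)$ of Lemma~\ref{lem:two}, the tiles form a grid of squares of side $\frac14$. Color them with four colors according to the parities of their row and column. If $z$ and $z'$ lie in different tiles of the same color, then one of their coordinates differs by at least $\frac14$. Since $R\subset\frac1{10}P_k$, the sets $z+R$ and $z'+R$ are then disjoint.

For a tile $T$, put
\[
\mu_T:=\sum_{y\in W}K\bigl((T-y)\cap X\bigr).
\]
Each tile lies in a translate of $\frac14Q_k$, so $\mu_T\le C_1$ by \eqref{eq:single2}. Also $\sum_T\mu_T=sK(X)\ge\lambda$. From now on we only consider tiles of one color, chosen so that their weights add up to at least $\lambda/4$.

The events that $T$ receives an arrow from $W$ are independent for different tiles, and they have probability at least $1-e^{-\mu_T/2}\ge\mu_T/(2+C_1)$. In each tile receiving such an arrow, select the head $z_T$ of one of them by a fixed rule. Call the tile successful if, in addition, the event in \eqref{eq:eta} occurs for $z=z_T$. Given the arrows, these events are independent because the sets $z_T+R$ are disjoint. They all have the same probability, by translation invariance. So the number $Y$ of successful tiles is a sum of independent Bernoulli variables, and
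\[
\EE Y\ge\frac{\eta\lambda}{4(2+C_1)}=8c_1\lambda .
\]
Disjointness also gives $|\cC(W;tK^{(l)})|\ge sY/2$. Now \eqref{eq:bern} with $h=1/4$ proves the claim.

Next, let $S:=\cC(A;tK^{(k)})$, and add to the $tK^{(l)}$-open edges an independent configuration with kernel $\kappa tK^{(l)}$. The union has kernel $(1+\kappa)tK^{(l)}$. Condition on $S$, and suppose that $s\le|S|<\infty$. The edges with no endpoint in $S$ keep their original law. So the cluster of $A$ in the union contains a set $S'$ distributed as the $\kappa$-extension of $S$ in $\Gamma$ for the kernel $tK^{(l)}$. Using \eqref{eq:spr2} with $T=\Gamma$ and $m=2s$, and \eqref{eq:laplace} for a subset $W\subset S$, we find
\[
\PP(|S'|<2s\mid S)\le e^{1-c_1\kappa\lambda}.
\]
If $S$ is infinite there is nothing to prove, and $|S|<s$ has probability $f(k,t,s)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass} (completed)]
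For $i\ge0$, put
\[
s_i:=2^is_0,\qquad\kappa_i:=\frac{\eps}{4(i+1)^2},\qquad t_i:=\prod_{j<i}(1+\kappa_j),\qquad\lambda_i:=(i+1)^3\lambda_0 .
\]
Then $1\le t_i\le e^{\eps/2}\le1+\eps$. We choose $\lambda_0\ge C_1$, depending only on $\eps$, $\delta$ and $\eta$, such that
\begin{equation}\label{eq:errors}
\sum_{i\ge0}e^{1-c_1\kappa_i\lambda_i}\le\delta^3/4 .
\end{equation}
We construct indices $N=k_0>k_1>\dots\ge2$ with
\[
f(k_i,t_i,s_i)\le\delta^3/4+\sum_{j<i}e^{1-c_1\kappa_j\lambda_j}.
\]
By \eqref{eq:errors}, all these triples are admissible. The case $i=0$ is hypothesis (a).

Given $k_i$, we stop if $s_iK(\Gamma\setminus Q_{k_i})<\lambda_i$. Otherwise, since $\supp K\subset Q_2$, there is a largest index $k_{i+1}\in[2,k_i)$ with $s_iK(Q_{k_{i+1}}\setminus Q_{k_i})\ge\lambda_i$. Lemma~\ref{lem:double} gives the required bound for $f(k_{i+1},t_{i+1},s_{i+1})$. By maximality and \eqref{eq:single1},
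\[
s_iK(Q_{k_{i+1}}\setminus Q_{k_i})\le\lambda_i+C_1\le2\lambda_i .
\]
The indices decrease, so the construction stops. Adding these bounds and the stopping inequality, we conclude that
\[
s_0K(\Gamma\setminus Q_N)\le\sum_{i\ge0}2^{1-i}\lambda_i=:C_*.\qedhere
\]
\end{proof}

\section{Proof of the truncation theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:uniform} (completed)]
We use the universal constants
\[
\eps:=1,\qquad\delta_0:=10^{-N_0},\qquad\delta:=\delta_0^2,\qquad C_*:=C_*(1,\delta,\delta^2/2),
\]
and we fix $C_0>16C_*$ with $2e^{1-C_0/64}\le\delta^3/4$. Suppose that $J$ satisfies the hypotheses but does not percolate, and put $K:=J/4$.

Choose $\pi:\Gamma\to\R^2$ such that $\pi x$ and $\pi y$ are linearly independent whenever $x,y\in\supp J$ are independent over $\Z$. This is possible because we only have to avoid the zeros of finitely many nonzero polynomials on $\operatorname{Hom}(\Gamma,\R^2)$. Then choose $r>0$ so small that no strip of half-width $r$ contains two linearly independent vectors of the finite set $\pi(\supp J)$.

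Since $4K$ does not percolate, Lemma~\ref{lem:point} shows that Lemma~\ref{lem:barriers} applies to $2K$ and $A=\{0\}$. Let $Q$ be the last polygon of the resulting $\delta$-barrier sequence. It lies in a strip of half-width $r$, so $Q\cap\supp J$ generates a subgroup of rank at most one. Hence
\begin{equation}\label{eq:perp}
K(\Gamma\setminus Q)\ge J_\perp/4 .
\end{equation}
Theorem~\ref{thm:mass} with $s_0=1$ gives $K(\Gamma\setminus Q)\le C_*\le\|J\|_1/8$. So the kernel $K':=K1_Q$ has mass at least $\|J\|_1/8$.

Let $s:=\lceil\|J\|_1/(4\|J\|_\infty)\rceil$, and explore $\cC(0;K')$ one vertex at a time. As long as fewer than $s$ vertices have been found, the edges from the current vertex to new vertices have total weight at least
\[
\|J\|_1/8-(s-1)\|J\|_\infty/4\ge\|J\|_1/16 .
\]
The number of new neighbors thus has conditional mean at least $\|J\|_1/32$. By \eqref{eq:bern}, it is smaller than two with conditional probability at most $q:=e^{1-C_0/64}$. We compare the exploration with a branching process having no children with probability $q$ and two children otherwise. This gives
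\[
\PP\bigl(|\cC(0;K')|<s\bigr)\le\frac q{1-q}\le\frac{\delta^3}4 .
\]
So Theorem~\ref{thm:mass} also applies with $s_0=s$. Together with \eqref{eq:perp}, it yields
\[
\frac{\|J\|_1J_\perp}{16\|J\|_\infty}\le sK(\Gamma\setminus Q)\le C_*<\frac{C_0}{16},
\]
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:summable} (completed)]
Suppose that $(1+\eps)^2J_n$ does not percolate for any $n$. We choose the parameters in the following order.
\begin{enumerate}
\item Let $\delta_0$ be given by Lemma~\ref{lem:seed}, and put
\[
\delta:=\delta_0^2,\qquad\eta:=\theta\delta^2/4,\qquad C_*:=C_*(\eps,\delta,\eta),\qquad\delta_1:=\tfrac14\delta^6e^{-C_*}.
\]
\item Choose a finite set $A=-A\ni0$ with $\PP(A\cap\cC_\infty=\varnothing)<\delta_1$.
\item For this set, let $r_1$ be given by Lemma~\ref{lem:seed}, and let $\Lambda$ and $r_0$ be given by Lemma~\ref{lem:unique}(ii) with $\alpha=\eta$.
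\item Choose $r\ge\max\{r_0,r_1\}$ such that $\Lambda\subset\frac1{10}B_r$ and
\begin{equation}\label{eq:r}
\PP\bigl(|\cC(A;J_r)|<2|\Lambda|\bigr)\le\delta^3/4 .
\end{equation}
This is possible because the limit of this probability as $r\to\infty$ is less than $\delta_1$.
\item Using Lemma~\ref{lem:unique}(iii), choose $n\ge r$ such that $K:=J_n$ satisfies
\begin{equation}\label{eq:n}
\PP\bigl(\cC(A;K)\text{ lies in some strip of half-width }r\bigr)<\delta_1 .
\end{equation}
\end{enumerate}
By Lemmas~\ref{lem:seed} and \ref{lem:barriers}, there is a $\delta$-barrier sequence $\phi_1,\dots,\phi_{N+1}$ for $((1+\eps)K,A)$ such that $B_r\subset Q_N$ and the strip $\{|\phi_{N+1}|\le1\}$ has half-width less than $r$. In particular,
\begin{equation}\label{eq:sandwich}
J_r\le K^{(k)}\le J\qquad\text{for }2\le k\le N.
\end{equation}
The set $S:=\cC(A;K^{(N)})$ is almost surely finite. Let $s_0$ be the largest integer with $\PP(|S|<s_0)\le\delta^3/4$. By \eqref{eq:r} and \eqref{eq:sandwich}, we have $s_0\ge2|\Lambda|$.

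\medskip
\noindent\emph{Claim 1:} $K(\Z^d\setminus Q_N)\le C_*/s_0$.

We apply Theorem~\ref{thm:mass} to $\phi_1,\dots,\phi_N$. Hypothesis (a) holds by the definition of $s_0$. To check (b), let $k,t,s,R$ be as stated there, and suppose that $|\cC_R(A;tK^{(k)})|\ge s$ with probability at least $\delta^2/2$. By Harris' inequality,
\[
\PP\bigl(0\in\cC_\infty,\ |\cC_R(A;tK^{(k)})|\ge s\bigr)\ge\theta\delta^2/2=2\eta .
\]
Lemma~\ref{lem:unique}(ii) applies, by \eqref{eq:sandwich} and because $\Lambda\subset R$. So with probability at least $\eta$ we have $|\cC_R(0;tK^{(k)})|\ge s-|\Lambda|\ge s/2$. This is (b), and Claim 1 follows.

\medskip
\noindent\emph{Claim 2:} $\PP\bigl(\cC(A;K)\subset\{|\phi_{N+1}|\le1\}\bigr)\ge\delta_1$.

Consider the three events
\[
|S|\le s_0,\qquad S\subset\tfrac1{10}Q_N,\qquad\cC_{3Q_N}(A;K^{(N)})\subset\{|\phi_{N+1}|\le\tfrac1{20}\}.
\]
Their probabilities are at least $\delta^3/4$, $\delta^2$ and $\delta$, by the maximality of $s_0$, Lemma~\ref{lem:narrow} and \eqref{eq:barrier}, respectively. All three are preserved when edges are closed, so they occur together with probability at least $\delta^6/4$. In that case $S\subset\{|\phi_{N+1}|\le1\}$.

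These events only involve edges with displacement in $Q_N$. If $|S|\le s_0$, the other edges meeting $S$ have total $K$-weight at most $C_*$ by Claim 1. With conditional probability at least $e^{-C_*}$, none of them is $K$-open, and then $\cC(A;K)=S$. This proves Claim 2.

\medskip
Claim 2 contradicts \eqref{eq:n}, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (completed)]
The sequence $\beta_c(J_n)$ is nonincreasing and bounded below by $\beta_c(J)$. If $J$ is not summable, then for every $\beta>0$ Theorem~\ref{thm:nonsum} applies to $p=1-e^{-\beta J}$. Hence $\beta_c(J_n)\to0=\beta_c(J)$.

Now let $J$ be summable, and let $\beta>\beta_c(J)$. By (J2), the group generated by $\supp J$ is isomorphic to $\Z^{d'}$ with $d'\ge2$, and on this group $\beta J$ satisfies (S). By Theorem~\ref{thm:summable}, for every $\eps\in(0,1]$ the restriction of $(1+\eps)^2\beta J$ to some finite set percolates. So $\lim_n\beta_c(J_n)\le(1+\eps)^2\beta$. It remains to let $\eps\downarrow0$ and $\beta\downarrow\beta_c(J)$.
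\end{proof}

\appendix
\section{Appendix}

We prove the three geometric lemmas. All sets are regarded as subsets of $\R^2$.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Write $z'-w=\rho u$ with a unit vector $u$ and $0\le\rho\le a^{-1}+a/2$. The first inclusion follows from the triangle inequality. For $v\in H_u$ we have
\[
\|w+v-z'\|^2=\|v-\rho u\|^2\le\rho^2-2a\rho+1 .
\]
The right-hand side is convex in $\rho$. It equals $1$ at $\rho=0$ and $a^{-2}-\frac34a^2$ at $\rho=a^{-1}+a/2$. So it is at most $a^{-2}$, which means that $w+v\in M_{z'}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
By John's theorem, there is an ellipse $E$ with $E\subset Q\subset\sqrt2E$. Put $D:=6E$, so that $\frac16D\subset Q\subset\frac13D$. In coordinates in which $D$ is the unit disc, $Q$ contains a disc of radius $\frac16$, so its area exceeds $\frac1{12}$. The set in the statement lies in a rectangle with sides $\frac23$ and $40a$, whose area is $\frac{80}{3000}<\frac1{24}$.
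\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Choose $i,j\le k$ maximizing $|\det(\phi_i,\phi_j)|$. The maximum is positive since $Q_2$ is bounded. By Cramer's rule, every $\phi_l$ with $l\le k$ is a linear combination of $\phi_i$ and $\phi_j$ with coefficients in $[-1,1]$. Hence $|\phi_l|\le2$ on $P_k$, that is, $P_k\subset2Q_k$. The inclusion $Q_k\subset P_k$ holds by definition.
\end{proof}

\end{document}
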